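\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eee}{{\rm e}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Err}{\mathcal E}
\newcommand{\Bad}{\mathfrak B}

\begin{document}
\title{SINGULARITY OF CLUSTER AND VIRIAL EXPANSIONS\\ AT THE CONDENSATION POINT}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{cluster and virial expansions, condensation, essential singularity}

\begin{abstract}
We prove that the equation of state of a vapor has no analytic continuation past the condensation point, as a function of either the fugacity or the density. The result holds for the nearest-neighbor lattice gas (Ising model) at every subcritical temperature and, in the continuum, for the Widom--Rowlinson gas at large fugacity, in all dimensions $d\ge2$. The coefficients of the expansion of the pressure at condensation grow at the rate $(k!)^{1/(d-1)}$ predicted by droplet theory. For the lattice gas, condensation is therefore the first positive singularity of both the cluster and the virial expansion, as Mayer's theory asserts. Previous proofs, due to Isakov and to Friedli and Pfister, concern lattice models at sufficiently low temperature. Our argument needs no low-temperature expansion, and uses the cost of a droplet only up to a constant factor.
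\end{abstract}
\maketitle

\section{Introduction}

The \emph{virial expansion} gives the pressure of a dilute gas as a power series in the density, and the \emph{cluster expansion} gives it as a series in the fugacity. Mayer \cite{May} hoped to obtain from these series a theory of condensation: the gas should condense at the first singularity met when they are continued along the positive axis. The van der Waals equation suggests the opposite. Its isotherms pass analytically through the condensation point, and their continuation describes a supersaturated vapor. If real isotherms behaved in this way, the virial series could converge at densities where the gas has already condensed, and its sum would give no sign of the transition.

Andreev, Fisher and Langer \cite{And,Fis,Lan} argued that Mayer's picture is the correct one for short-range forces. A saturated vapor contains rare droplets of liquid, a droplet of volume $v$ having a probability of order $\exp(-\tau v^{(d-1)/d})$. These droplets should make the $k$-th derivative of the pressure grow like $(k!)^{d/(d-1)}$, too fast for a Taylor series to converge.

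Most rigorous work on the two expansions bounds their domain of validity from below. Lower bounds on the virial radius go back to Lebowitz and Penrose \cite{LP64}; for repulsive gases see Fern\'andez and Nguyen \cite{FN}, which is our starting point, and Jansen \cite{Jan}. Analyticity of the pressure is now known well beyond the cluster radius \cite{GJ}. Much less is known about where the continuation stops. The droplet mechanism was established for percolation by Kunz and Souillard \cite{KS}. Isakov \cite{Isa} proved that the pressure of the Ising model is singular at coexistence if the temperature is low enough. Friedli and Pfister extended his theorem to two-phase lattice models of Pirogov--Sinai type \cite{FP1} and to lattice Kac models \cite{FP2}, again at low temperature. We know of no proof that covers the whole coexistence line, and of none for a gas in the continuum. There are two difficulties:
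\begin{itemize}
\item[(D1)] Near the critical point there is no convergent expansion in microscopic contours.
\item[(D2)] Droplets enter the logarithm of the partition function together with terms of both signs, which could cancel them. Isakov's method excludes this through an almost exact determination of the complex disc in which each contour is stable.
\end{itemize}

The objective of this paper is to overcome both. We prove the singularity for the lattice gas at all subcritical temperatures (Theorem \ref{th:lattice}) and for the Widom--Rowlinson gas (Theorem \ref{th:wr}), a continuum system with repulsive two-body interactions. Both follow from one general criterion (Theorem \ref{th:gen}). The consequences for the virial expansion are in Theorem \ref{th:vir}.

For (D1) we write the random-cluster representation of the vapor as a function of independent variables, by means of a stochastic dynamics. This part builds on Martinelli and Olivieri \cite{MO}, on Harel and Spinka \cite{HS}, and on Ott \cite{Ott}, who combined such a coding with a cluster expansion to prove analyticity away from coexistence. The equilibrium input comes from \cite{Pis,Bod,DGR}.

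The main novelty is the treatment of (D2). We compute the $k$-th derivative on a torus whose side is polynomial in $k$, and regard all the large defects of the torus as a single object. The problem is then reduced to the $k$-th cumulant of one random variable, the total droplet volume. Its tail is known only up to constants in the exponent, but this suffices to find scales at which the tail is extremal. At these scales strict concavity makes one droplet exponentially more important than any combination of several, and no cancellation is possible.

\section{Assumptions and definitions}

Throughout, $d\ge2$ and
\[
\alpha=\frac{d-1}{d}\;,\qquad \eta=\frac1{d-1}=\frac1\alpha-1\;.
\]
We consider two gases.
\begin{itemize}
\item \emph{The lattice gas.} For finite $\Lambda\subset\Z^d$,
\[
\Xi_\Lambda(z)=\sum_{n\in\{0,1\}^\Lambda}z^{\sum_xn_x}\exp\Bigl(4\beta\sum_{\langle x,y\rangle}n_xn_y\Bigr),
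\]
the last sum running over nearest-neighbor pairs. In the variables $1-2n_x$ this is the Ising model at inverse temperature $\beta$, whose critical value we denote by $\beta_c$. Zero field corresponds to $z_c=\eee^{-4d\beta}$. For $\beta>\beta_c$ the gas condenses at $z_c$, the vapor being the plus phase. We set $t=\log(z/z_c)$.

\item \emph{The Widom--Rowlinson gas} \cite{WR}. There are two species in $\mathbb R^d$, $A$ with a fixed fugacity $\zeta$ and $B$ with fugacity $z$, and unlike particles exclude each other:
\[
\Xi_\Lambda(z)=\eee^{-\zeta|\Lambda|}\sum_{M,N\ge0}\frac{\zeta^Mz^N}{M!\,N!}\int_{\Lambda^{M+N}}\prod_{i,j}\mathbf 1\bigl[\|x_i-y_j\|_2>1\bigr]\,dx\,dy\;.
\]
Integrating out $A$ gives the one-component gas of penetrable spheres, for which $\zeta$ acts as an inverse temperature. For large $\zeta$ it condenses at $z_c=\zeta$ \cite{Rue}, the vapor being the phase rich in $A$. We set $t=z-z_c$.
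\end{itemize}

In both cases the pressure is $\beta p(z)=\lim|\Lambda|^{-1}\log\Xi_\Lambda(z)$ along cubes. The density is $\rho(z)=z\,\partial_z\beta p(z)$, wherever the derivative exists, and $\rho_v=\rho(z_c-)$ is the density of the saturated vapor. The cluster and virial expansions are the Taylor series of $\beta p$ at $z=0$ and at $\rho=0$. We write $\mathcal R_{\rm Vir}$ for the radius of the latter.

The coefficient of $t^k$ in $F$ is denoted by $[t^k]F$. Unless stated otherwise, distances are in the sup norm. The positive constants $c,C$ may depend on the model and may change from line to line.

\section{Results on cluster expansions}

\subsection{Basic results}

\begin{theorem}\label{th:lattice}
Consider the lattice gas with $d\ge2$ and any $\beta>\beta_c$.
\begin{itemize}
\item[(i)] There are real numbers $a_k$ such that, for every $n$,
\[
\beta p=\sum_{k=0}^na_kt^k+o(|t|^n)\qquad\text{as }t\uparrow0\;.
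\]
\item[(ii)] $|a_k|\le C^k(k!)^{1/(d-1)}$ for all $k\ge1$, and $a_k\ge c^k(k!)^{1/(d-1)}$ for infinitely many $k$.
\item[(iii)] No function analytic in a neighborhood of $z_c$ agrees with $\beta p$ on an interval $(z_c-\epsilon,z_c)$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{th:wr}
For each $d\ge2$ there is a $\zeta_0$ such that {\rm(i)--(iii)} hold for the Widom--Rowlinson gas whenever $\zeta\ge\zeta_0$.
\end{theorem}

Part (iii) follows from (i) and (ii), because the $a_k$ would be the Taylor coefficients of the continuation.

\begin{remark}
By the Lee--Yang theorem \cite{LY}, the cluster expansion of the lattice gas converges to $\beta p$ for $|z|<z_c$. Theorem \ref{th:lattice} says that $z_c$ itself is a singular point of its sum. In magnetic terms, at every $\beta>\beta_c$ the Ising free energy cannot be continued from positive fields through zero field.
\end{remark}

\begin{remark}
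Droplet theory predicts that the lower bound in (ii) holds for all large $k$, with a sharp constant given by the Wulff construction. We do not prove this refinement.
\end{remark}

\subsection{A more general criterion}

Two sites of $\Z^d$, or of $\Z^d\times\mathbb N$ with $\mathbb N=\{0,1,\dots\}$, are \emph{adjacent} if their sup distance is $1$. Connectedness of sets of sites always refers to this relation. The \emph{hull} of a finite $\Gamma\subset\Z^d$ is the complement of the infinite component of $\Z^d\setminus\Gamma$. Every axis-parallel line through the hull meets $\Gamma$. Hence the hull has the same diameter as $\Gamma$ and, by the Loomis--Whitney inequality, at most $|\Gamma|^{1/\alpha}$ sites.

\begin{definition}[{\bf Droplet model}]
A \emph{droplet model} consists of the following translation-covariant data.
\begin{itemize}
\item A random graph with marked vertices, described by a field $\omega=(\omega_x)_{x\in\Z^d}$. The variable $\omega_x$ determines the finitely many vertices of \emph{block} $x$. Edges join only equal or adjacent blocks $x,x'$, and are determined by $\omega_x,\omega_{x'}$. The components of the graph are called \emph{$\omega$-clusters}. The position and the diameter of an $\omega$-cluster are those of the set of blocks it meets.
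\item A rule that colors each finite $\omega$-cluster \emph{liquid} or \emph{vapor}, looking only at that $\omega$-cluster. Infinite $\omega$-clusters are vapor.
\item An observable $X_x\in[0,1]$, which depends on the colored vertices of the blocks within distance $1$ of $x$, and does not decrease when vertices turn liquid.
\end{itemize}
We write $X_x^{(s)}$ for the value of $X_x$ after all $\omega$-clusters of diameter larger than $s$ are recolored vapor.
\end{definition}

We need three hypotheses. Let $\Delta_L=\{1,\dots,L\}^d$.
\begin{itemize}
\item[(H1)] \emph{Coding.} There are i.i.d.\ variables $U_y$, $y\in\Z^d\times\mathbb N$. Each site $y$ is declared \emph{good} or \emph{bad} by the variables within distance $9$ of it, and is bad with probability at most $\varepsilon$. Let $\Bad_x$ be the component of bad sites containing $(x,0)$, which is empty if that site is good. Then $\omega_x$ is a function of $\Bad_x$ and of the variables within distance $10$ of $\Bad_x\cup\{(x,0)\}$. These rules commute with the translations of $\Z^d$.
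\item[(H2)] \emph{Enclosure.} Almost surely, each finite $\omega$-cluster of diameter at least $3$ is contained in the hull of a connected set $\Gamma$, lying within distance $1$ of it, such that all sites of $\Gamma\times\{0\}$ are bad.
\item[(H3)] \emph{Existence of droplets.} For all large $L$,
\[
\PP\Bigl(\sum_{x\in\Delta_L}\bigl(X_x-X_x^{(L/10)}\bigr)\ge cL^d\Bigr)\ge\eee^{-CL^{d-1}}\;.
\]
\end{itemize}

\begin{theorem}\label{th:gen}
There is an $\varepsilon_0(d)>0$ with the following property. Suppose that a droplet model satisfies {\rm(H1)--(H3)} with $\varepsilon\le\varepsilon_0$, and that
\[
\psi(t)=\lim_{L\to\infty}L^{-d}\log\EE\exp\Bigl(t\sum_{x\in\Delta_L}X_x\Bigr)
\]
exists for small $t\le0$. Then $\psi$ has an asymptotic expansion $\sum_{k\ge1}\kappa_kt^k/k!$ as $t\uparrow0$. Moreover $|\kappa_k|\le C^k(k!)^{d/(d-1)}$ for all $k$, and for every large $K$ there is a $k\in[K/\log K,K]$ with
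\[
\kappa_k\ge c^k(k!)^{d/(d-1)}\;.
\]
\end{theorem}

This theorem is proven in Section \ref{sec:gen}. Its hypotheses are verified for the two gases in Section \ref{sec:models}.

\section{Results on virial expansions}

\begin{theorem}\label{th:vir}\
\begin{itemize}
\item[(i)] Under the hypotheses of Theorem \ref{th:lattice} or \ref{th:wr}, there is no function $P$, analytic in a neighborhood of $\rho_v$, such that $\beta p(z)=P(\rho(z))$ on an interval $(z_c-\epsilon,z_c)$.
\item[(ii)] For the lattice gas with $\beta>\beta_c$, the sum of the virial series continues analytically along $[0,\rho_v)$ and is singular at $\rho_v$. In particular
\[
\mathcal R_{\rm Vir}\le\rho_v=\frac{1-m^*(\beta)}2\;,
\]
where $m^*(\beta)$ is the spontaneous magnetization.
\end{itemize}
\end{theorem}

Thus every positive density in the open disc of convergence of the virial series of the lattice gas belongs to the vapor phase. The proof is in Section \ref{sec:vir}.

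\section{Proof of the general criterion}\label{sec:gen}

\subsection{Preliminary bounds: local approximations}

Sites at distance larger than $18$ are bad independently. So $n$ given sites are all bad with probability at most $\bar\varepsilon^{\,n}$, where $\bar\varepsilon=\varepsilon^{1/37^{d+1}}$. There are at most $C_d^n$ connected sets of $n$ sites containing a given site. We choose $\varepsilon_0$ so that
\begin{equation}\label{eq:peierls}
C_d\,\bar\varepsilon\,\eee^{3^d}\le\eee^{-4}\;.
\end{equation}

Fix an integer $s\ge10$. A bad component is \emph{rooted at $x$} if it contains $(x,0)$, and \emph{large} if it has at least $s$ sites. Put
\[
f_x^{(s)}=X_x^{(s)}\;\mathbf 1[\text{no large component is rooted within distance }2s\text{ of }x]\;.
\]
Then $0\le f_x^{(s)}\le X_x$. By (H1), $f_x^{(s)}$ depends only on the $U_{(x',j)}$ with $|x'-x|\le4s$. By (H2),
\begin{equation}\label{eq:witness}
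f_x^{(s)}\ne X_x\ \Longrightarrow\ \text{a connected set of $n\ge s$ bad sites comes within distance $2n$ of $(x,0)$.}
\end{equation}
In particular $\PP(f^{(s)}_x\ne X_x)\le C\eee^{-s}$.

Let $\kappa_k^{(s)}$ be the sum over $x_2,\dots,x_k$ of the joint cumulants of $f^{(s)}_0,f^{(s)}_{x_2},\dots,f^{(s)}_{x_k}$. At most $(Cks)^{dk}$ terms are nonzero. By the moment--cumulant formula, a joint cumulant of $k$ variables with values in $[0,1]$ changes by at most $k^{3k}\epsilon$ when their law changes by $\epsilon$ in total variation. Hence $|\kappa_k^{(s+1)}-\kappa_k^{(s)}|\le(Cks)^{Ck}\eee^{-s}$. We define $\kappa_k=\lim_s\kappa_k^{(s)}$. Then, for large $s$,
\begin{equation}\label{eq:kappa}
|\kappa_k-\kappa_k^{(s)}|\le\eee^{-s/2}\qquad\text{for all }k\le\sqrt s\;.
\end{equation}

Partition $\Z^d$ into cubes of side $s$, called \emph{boxes} and indexed by $i\in\Z^d$. Let $Y_i$ collect the variables $U_{(x,j)}$ with $x$ in box $i$, and let $F_i\in[0,s^d]$ be the sum of $f_x^{(s)}$ over that box. The $Y_i$ are independent, and $F_i$ depends on the $Y_{i'}$ with $|i'-i|\le4$.

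\begin{lemma}\label{lem:kp}
There is a $\delta=\delta(d)\le9^{-d}/2$ with the following property, on $\Z^d$ or on a torus. Let the $Y_i$ be independent with arbitrary laws. Let finitely many complex functions $h_i$ of $(Y_{i'})_{|i'-i|\le4}$ satisfy $|h_i|\le1$ and $\EE|h_i|\le3\delta$. Then $\log\EE\prod_i(1+h_i)$ is given by an absolutely convergent cluster expansion, in which the terms involving a given $h_i$ have total modulus at most $1$.
\end{lemma}

\begin{proof}
Expand the product, and split each set of indices into polymers by joining indices at distance at most $8$. The expectation factorizes over polymers. A polymer with $n$ indices contains $n/17^d$ independent factors, so its weight has modulus at most $(3\delta)^{n/17^d}$. For small $\delta$ the Koteck\'y--Preiss criterion \cite{KP} applies.
\end{proof}

Put $t_s=\delta s^{-d}$, so that $|\eee^{tF_i}-1|\le2\delta$ for $|t|\le t_s$. For real $|t|\le t_s$, let $\PP_t$ be $\PP$ tilted by $\exp(t\sum F_i)$, the sum being over any finite set of boxes. If an event $E$ depends on $n$ of the $Y_i$, it is independent of all but $9^dn$ of the $F_i$. Hence
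\begin{equation}\label{eq:tilt}
\PP_t(E)\le\eee^{n}\,\PP(E)\;.
\end{equation}

\begin{lemma}\label{lem:asym}
For every $n$, $\psi(t)=\sum_{k=1}^n\kappa_kt^k/k!+o(|t|^n)$ as $t\uparrow0$.
\end{lemma}

\begin{proof}
Define $\psi_s$ as $\psi$, with $f^{(s)}$ in place of $X$. By Lemma \ref{lem:kp} it is analytic and bounded by $1$ for $|t|\le t_s$, and its derivatives at $0$ are the $\kappa_k^{(s)}$. Let $-t_s\le t\le0$. Since $f^{(s)}\le X$, we have $\psi(t)\le\psi_s(t)$.

The event that $n'$ given sites are bad depends on at most $3^dn'$ boxes. So \eqref{eq:peierls}, \eqref{eq:witness} and \eqref{eq:tilt} give $\PP_t(f_x^{(s)}\ne X_x)\le C\eee^{-s}$. Jensen's inequality under $\PP_t$ yields $\psi(t)\ge\psi_s(t)-C\eee^{-s}$.

Now take $s=\lceil\log^2|t|\rceil$. The Taylor remainder of $\psi_s$ after order $n$ is at most $2(|t|/t_s)^{n+1}=o(|t|^n)$, and \eqref{eq:kappa} finishes the proof.
\end{proof}

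\subsection{Expression of the coefficients}

From here on $K\to\infty$ is an integer parameter, to which the symbols $o(\cdot)$ refer. Put
\[
s=\lceil\log^2K\rceil\;,\qquad m_0=K\log^2K\;,\qquad v_0=K^{1/\alpha}/\log K\;,
\]
and let $\ell\in[K^4,2K^4]$ be a multiple of $s$. In the next statement $m$ stands for the total size of the defects on a torus of side $\ell$, and $D$ for the volume of the droplets.

\begin{proposition}\label{prop:rep}
For large $K$ there are, on some probability space, random variables $m,D\ge0$ and a random function $\Err(t)$, analytic for $|t|\le K^{-\eta}\log^2K$ and real for real $t$, such that:
\begin{itemize}
\item[(a)] $\EE\,\eee^m=1+o(1)$, $\ m\le m_0$, $\ D\le C(m^{1/\alpha}+s^dm)$ and $|\Err(t)|\le mK^{-\eta^2/5}$.
\item[(b)] $\PP(D\ge v_0)\ge\exp(-Cv_0^\alpha)$.
\item[(c)] With $\Phi(t)=\EE\,\eee^{tD+\Err(t)}$, for $K/\log K\le k\le K$,
\[
\Bigl|\frac{\ell^d\kappa_k}{k!}-[t^k]\log\Phi\Bigr|\le(\log K)^{Ck}\;.
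\]
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: the torus.} Take i.i.d.\ variables $U_y$ on $(\Z/\ell\Z)^d\times\mathbb N$. Let $R=K^2$ and
\[
N=\sum_xf_x^{(R)}\;,\qquad N_0=\sum_xf_x^{(s)}=\sum_iF_i\;,\qquad D=N-N_0\;.
\]
A nonzero joint cumulant of $k\le K$ of the $f_x^{(R)}$ involves a region of diameter at most $8KR<\ell/2$. So the $k$-th cumulant of $N$ is exactly $\ell^d\kappa_k^{(R)}$.

Suppose that all rooted bad components have fewer than $R$ sites. Then the rule of (H1) defines $\omega$ on the torus, and $f^{(R)}_x=X^{(R)}_x\ge f_x^{(s)}$. For $\omega$-clusters of diameter at most $R$, (H2) is then a statement about windows of diameter $O(R)$, so it holds almost surely on the torus too.

\smallskip
\emph{Step 2: dangerous boxes.} Let $L_i$ be the event that a large component is rooted in box $i$. It depends on the $Y_{i'}$ with $i'\in T_i=\{i':|i'-i|\le2\}$, and $\PP(L_i)\le s^d\eee^{-s}$. We enlarge it so that it stays unlikely under conditioning. The device is modeled on Beck's approach to the local lemma \cite{Beck}.

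Put $\delta'=\delta2^{-5^d}$. By downward induction on $T\subset T_i$ define events $H^T$, each depending on $Y_T$, by
\[
H^{T_i}=L_i\;,\qquad H^T=\bigl\{\PP(H^{T'}\mid Y_T)>\delta'\text{ for some }T\subsetneq T'\subset T_i\bigr\}\;.
\]
Box $i$ is \emph{dangerous} if $H_i=\bigcup_TH^T$ occurs. Repeated use of Markov's inequality gives $\PP(H_i)\le Cs^d\eee^{-s}$. Moreover, for any configuration $y\notin H_i$ and any set $T$ of boxes,
\begin{equation}\label{eq:danger}
\PP(H_i\mid Y_T=y_T)\le\delta\;.
\end{equation}
Indeed, $\PP(H^{T'}\mid Y_T=y_T)$ vanishes if $T'\subset T$. Otherwise it is at most $\delta'$, because $y\notin H^{T\cap T'}$.

Let $\Bad$ be the union of the large rooted components, $S$ the set of dangerous boxes, and $m=|\Bad|+|S|$. Summing over families of disjoint connected sets, and over sets of boxes, we find
\[
\EE\,\eee^{2|\Bad|}\le\exp\Bigl(\ell^d\sum_{n\ge s}(C_d\bar\varepsilon\eee^2)^n\Bigr)\;,\qquad
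\EE\,\eee^{2|S|}\le\bigl(1+\eee^2\,\PP(H_0)^{1/9^d}\bigr)^{\ell^d}\;.
\]
Both bounds tend to $1$, so $\EE\,\eee^m=1+o(1)$. Note that $m=0$ exactly when $S=\emptyset$.

\smallskip
\emph{Step 3: revealing the defects.} Assume $m\le m_0$. Let $\mathcal H$ be the union of the hulls of the components of $\{x:(x,0)\in\Bad\}$. Then $|\mathcal H|\le m^{1/\alpha}$. Consider the boxes that are dangerous, or meet $\mathcal H$, or meet the projection of $\Bad$. Let $\mathcal V$ be the set of boxes whose index is within distance $10$ of one of these. Then $|\mathcal V|\le Cm^{1/\alpha}$. We condition on
\[
\mathcal G=(\Bad,S,Y_{\mathcal V})\;,
\]
and make two claims.

First, $D$ is determined by $\mathcal G$ and obeys the bound in (a). By (H2), each $\omega$-cluster with diameter in $(s,R]$ lies in $\mathcal H$. So $x$ contributes to $D$ only if it is within distance $1$ of $\mathcal H$, or within distance $2s$ of a root of $\Bad$. This gives the bound. For such $x$, the data $\mathcal G$ determine $f_x^{(s)}$. By (H1) they also determine $\omega$ within distance $2s$ of all such $x$, since each rooted component is small or belongs to $\Bad$. An $\omega$-cluster near $x$ of diameter at most $R$ has diameter at most $s$ or lies in $\mathcal H$. Hence all these $\omega$-clusters can be read off, and so can $X^{(R)}_x$.

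Second, given $\mathcal G$, the remaining $Y_i$ have the product law conditioned on $\bigcap_{i\notin S}H_i^c$. To see this, change the $Y_i$ outside $\mathcal V$ without making any box outside $S$ dangerous. The boxes of $S$ remain dangerous, and the components of $\Bad$ remain components. Any large rooted component has its roots in boxes of $S$, and $Y_{\mathcal V}$ determines which sites there are roots of large components. So $\mathcal G$ is unchanged.

\smallskip
\emph{Step 4: the conditional expansion.} By the second claim, $\EE[\eee^{tN_0}\mid\mathcal G]=Z_{\mathcal G}(t)/Z_{\mathcal G}(0)$, where
\[
Z_{\mathcal G}(t)=\EE'\Bigl[\prod_i\eee^{tF_i}\prod_{i\notin S}\mathbf 1_{H_i^c}\Bigr]
\]
and $\EE'$ is the product measure with $Y_{\mathcal V}$ frozen. By \eqref{eq:danger}, Lemma \ref{lem:kp} applies to $Z_{\mathcal G}(t)$ for $|t|\le t_s$. Write $Z_\emptyset$ for the case $m=0$, and put
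\[
g(t)=\log\frac{Z_\emptyset(t)}{Z_\emptyset(0)}\;,\qquad \Err(t)=\log\frac{Z_{\mathcal G}(t)}{Z_{\mathcal G}(0)}-g(t)\;.
\]
Then $|g|\le2\ell^d$ and
\begin{equation}\label{eq:cond}
\EE[\eee^{tN}\mid\mathcal G]=\eee^{g(t)+tD+\Err(t)}\;.
\end{equation}
The expansions of $\log Z_{\mathcal G}$ and $\log Z_\emptyset$ differ only in terms that involve a box within distance $4$ of $\mathcal V$. So $|\Err|\le Cm^{1/\alpha}$ for $|t|\le t_s$. As $\Err(0)=0$, the Schwarz lemma gives
\begin{equation}\label{eq:schwarz}
|\Err(t)|\le Cm^{1/\alpha}\frac{|t|}{t_s}\;,\qquad|\Err(t)-t\Err'(0)|\le Cm^{1/\alpha}\frac{|t|^2}{t_s^2}\;.
\end{equation}

We need a better bound on $\Err'(0)$. For real $|t|\le t_s$, \eqref{eq:tilt} gives $\PP_t(S=\emptyset)\ge1/2$. Thus $\EE\,\eee^{tN_0}\le2\eee^{g(t)}$, and therefore $\EE[\eee^{\Err(t)};m\le m_0]\le2$. Apply Markov's inequality at $t=\pm t_sm_0^{-\eta/2}$, where the second bound in \eqref{eq:schwarz} is at most $Cm_0$. It follows that, for a suitable $C$, the $\mathcal G$-measurable event
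\[
\mathcal T=\bigl\{m\le m_0,\ |\Err'(0)|\le Cm_0^{1+\eta/2}/t_s\bigr\}
\]
has probability at least $1-6\eee^{-m_0}$. The probability measure of the proposition is $\PP(\,\cdot\mid\mathcal T)$.

\smallskip
\emph{Step 5: verification.} Let $|t|\le K^{-\eta}\log^2K$. On $\mathcal T$, the two bounds \eqref{eq:schwarz} give
\[
|\Err(t)|\le(\log K)^C\min\bigl\{m\,(m/K)^\eta,\ K^{1-\eta/2}\bigr\}\;.
\]
Use the first when $m\le K^{1-\eta/4}$ and the second otherwise. This completes (a).

On $\mathcal T$ all terms of $D$ are nonnegative. Choose $L$ of order $v_0^{1/d}$ with $cL^d\ge v_0$, where $c$ is the constant of (H3). The sum of $f^{(R)}_x-f_x^{(s)}$ over $\Delta_L$ has the same law on the torus as on $\Z^d$. There it is at least the sum in (H3), except with probability $CL^d\eee^{-R}$. Since $L^{d-1}=o(m_0)$, (b) follows.

Finally, $0\le N\le\ell^d$, so conditioning on $\mathcal T$ changes the $k$-th cumulant of $N$ by at most $6\ell^{dk}k^{3k}\eee^{-m_0}\le1$. By \eqref{eq:cond}, the conditioned cumulant is $k!\,[t^k](g+\log\Phi)$. Part (c) follows from $|[t^k]g|\le2\ell^dt_s^{-k}$ and from \eqref{eq:kappa} with $R$ in place of $s$.
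\end{proof}

\subsection{Dominance of a single droplet}

We first check that a perturbation of size $o(k)$ in an exponent does not change the sign of the $k$-th coefficient.

\begin{lemma}\label{lem:saddle}
Let $u$ be analytic for $|\xi|\le2$ and real for real $\xi$. As $k\to\infty$ and $\sup|u|\to0$, the coefficient $[\xi^k]\eee^{k(\xi+u(\xi))}$ is positive and equals $\eee^{k+o(k)}$.
\end{lemma}

\begin{proof}
Put $q(\xi)=\xi+u(\xi)$, and choose a real $r=1+o(1)$ with $rq'(r)=1$. The coefficient is real and equals
\[
\frac{\eee^{kq(r)}}{2\pi r^k}\int_{-\pi}^\pi\eee^{kG(\vartheta)}\,d\vartheta\;,\qquad G(\vartheta)=q(r\eee^{{\rm i}\vartheta})-q(r)-{\rm i}\vartheta\;.
\]
Here $G(0)=G'(0)=0$, and $G$ converges in $C^2$ to $\eee^{{\rm i}\vartheta}-1-{\rm i}\vartheta$. Hence ${\rm Re}\,G\le-c\vartheta^2$. By dominated convergence, $\sqrt k$ times the integral tends to $\sqrt{2\pi}$.
\end{proof}

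Define
\[
J(w)=\begin{cases}w^\alpha/\alpha\;,&0\le w\le1\;,\\ 1/\alpha+\log w\;,&w\ge1\;.\end{cases}
\]
This function is increasing and strictly concave, and
\begin{equation}\label{eq:J}
1/\alpha+\log w\le J(w)\le w^\alpha/\alpha\;.
\end{equation}

\begin{proposition}\label{prop:dom}
In the setting of Proposition \ref{prop:rep}, let $k\in[K/\log K,K]$ and $v\ge ck^{1/\alpha}$, and put $W=D/v$. Suppose that, uniformly in $w>0$,
\begin{equation}\label{eq:upper}
\PP(W\ge w)\le\eee^{-kJ(w)+o(k)}\;.
\end{equation}
Then $|[t^k]\log\Phi|\le(v/k)^k$ for large $K$. If in addition
\begin{equation}\label{eq:lower}
\PP(W\ge1)\ge\eee^{-k/\alpha-o(k)}\;,
\end{equation}
then $[t^k]\log\Phi\ge\eee^{-2k}(v/k)^k$ for large $K$.
\end{proposition}

\begin{proof}
Since $J(W)\le C\log K$, integration of \eqref{eq:upper} gives
\begin{equation}\label{eq:moment}
\EE\,\eee^{kJ(W)}\le\eee^{o(k)}\;.
\end{equation}
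Change variables to $t=k\xi/v$, so that $tD=k\xi W$. We must estimate $[\xi^k]\log\Phi$. Let $A=\eee^3$. The disc $|\xi|\le2A$ lies in the domain of $\Err$, because $k/v\le Ck^{-\eta}$. On this disc $\Err=o(k)$, uniformly in the randomness.

\smallskip
\emph{Small droplets.} Let $\theta\in(0,1/A)$ be a constant and suppose $W<\theta$. By (a), either $D\le Cs^dm$ or $D^\alpha\le Cm$. In the first case $|t|D=o(1)m$. In the second case $k\le Cv^\alpha$ gives
\[
|t|D\le Cv^{\alpha-1}D=CW^{1-\alpha}D^\alpha\le C\theta^{1/d}m\;.
\]
Fix $\theta$ so small that $|tD+\Err|\le m$ in both cases. Then $\Phi_0=\EE[\eee^{tD+\Err};W<\theta]$ satisfies
\[
|\Phi_0-1|\le\EE[\eee^m-1]+\PP(W\ge\theta)=o(1)\qquad\text{for }|\xi|\le2A\;.
\]
Hence $|[\xi^k]\log\Phi_0|\le A^{-k}$. Put $\widetilde\Err=\Err-\log\Phi_0$, which is still $o(k)$ and real for real $\xi$. Near $\xi=0$,
\begin{equation}\label{eq:log}
\log\Phi=\log\Phi_0+\sum_{j\ge1}\frac{(-1)^{j-1}}j\Psi^j\;,\qquad\Psi=\EE\bigl[\eee^{k\xi W+\widetilde\Err};W\ge\theta\bigr]\;.
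\end{equation}

\smallskip
\emph{Several large droplets.} Write $\Psi^j$ as an expectation over $j$ independent copies, and let $\Sigma=W_1+\dots+W_j$. Inside the expectation, apply Cauchy's estimate on the circle of radius $\min\{A,1/\Sigma\}$. This gives
\[
|[\xi^k]\Psi^j|\le\eee^{k+j\,o(k)}\,\EE\bigl[A^{-k}+\Sigma^k;\ W_1,\dots,W_j\ge\theta\bigr]\;.
\]
By concavity, $J(w)+J(w')-J(w+w')$ increases in $w$ and in $w'$. So for $w,w'\ge\theta$ it is at least $\gamma=2J(\theta)-J(2\theta)>0$. With \eqref{eq:J},
\[
\log\Sigma\le J(\Sigma)-\frac1\alpha\le\sum_{i=1}^jJ(W_i)-(j-1)\gamma-\frac1\alpha\;.
\]
Using \eqref{eq:upper} and \eqref{eq:moment}, we obtain
\begin{equation}\label{eq:j}
|[\xi^k]\Psi^j|\le\eee^{k+j\,o(k)}\Bigl(\eee^{-3k-jkJ(\theta)}+\eee^{-k/\alpha-(j-1)\gamma k}\Bigr)\;.
\end{equation}
The sum of these bounds over $j\ge1$ is at most $\eee^{-\eta k+o(k)}$. This proves the first assertion. The sum over $j\ge2$ is at most $\eee^{-(\eta+c)k}$, since $\eta\le1$.

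\smallskip
\emph{One large droplet.} As above, the part of $[\xi^k]\Psi$ with $W<1/A$ has modulus at most $\eee^{-2k+o(k)}$. If $W\ge1/A$, Lemma \ref{lem:saddle} in the variable $W\xi$ gives
\[
[\xi^k]\,\eee^{k\xi W+\widetilde\Err}=W^k\eee^{k+o(k)}>0\;.
\]
By \eqref{eq:lower}, these positive terms add up to at least $\eee^{-\eta k-o(k)}$. All other contributions to \eqref{eq:log} are exponentially smaller. So $[\xi^k]\log\Phi\ge\eee^{-2k}$.
\end{proof}

\subsection{Proof of Theorem \ref{th:gen}}

The asymptotic expansion is Lemma \ref{lem:asym}. For the bounds, let $I(v)=-\log\PP(D\ge v)$. Parts (a) and (b) of Proposition \ref{prop:rep} give
\begin{equation}\label{eq:I}
I(v)\ge cv^\alpha\quad\text{for all }v\ge K\;,\qquad I(v_0)\le Cv_0^\alpha\;.
\end{equation}
In both applications below $K/v\to0$. Then \eqref{eq:upper} is trivial for $w<K/v$, since $J(w)=o(1)$ there.

\smallskip
\emph{Upper bound.} Take $k=K$ and $v=Mk^{1/\alpha}$, with $M$ a large constant. Then \eqref{eq:upper} follows from \eqref{eq:I} and \eqref{eq:J}. Propositions \ref{prop:rep}(c) and \ref{prop:dom} give $|\kappa_k|/k!\le(Ck^\eta)^k$, which is the claimed bound.

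\smallskip
\emph{Lower bound.} Put $\lambda=(\log\log K)^{-1/2}$. Let $v\ge K$ minimize the lower semicontinuous function
\[
I(v)\,v^{-\alpha}\,\eee^{\lambda|\log(v/v_0)|}\;.
\]
By \eqref{eq:I} a minimizer exists. It satisfies $c\le I(v)v^{-\alpha}\le C$ and $|\log(v/v_0)|\le C/\lambda$. Set $k=\lfloor\alpha I(v)\rfloor$. Then $k=K(\log K)^{-\alpha+o(1)}$ lies in $[K/\log K,K]$. Also $v\ge ck^{1/\alpha}$, and \eqref{eq:lower} holds. For $w\ge K/v$, minimality gives
\[
I(wv)\ge\frac k\alpha\,w^\alpha\,\eee^{-\lambda|\log w|}\;.
\]
As $\lambda\to0$, the right side is at least $kJ(w)-o(k)$, uniformly in $w$. For bounded $w$ this follows from \eqref{eq:J}, and for large $w$ from the logarithmic growth of $J$. So \eqref{eq:upper} holds too. Propositions \ref{prop:rep}(c) and \ref{prop:dom} give
\[
\frac{\kappa_k}{k!}\ge\ell^{-d}\Bigl[\eee^{-2k}(v/k)^k-(\log K)^{Ck}\Bigr]\ge(ck^\eta)^k\ge c^k(k!)^\eta\;.\qed
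\]

\section{Proof of the cluster expansion results}\label{sec:models}

\subsection{The two gases as droplet models}

Tile space by cubes $Q_x$ of side $b$, $x\in\Z^d$. These are the blocks. Let $Q_x^{[n]}$ be the union of the $Q_{x'}$ with $|x'-x|\le n$, and let $\Lambda_n=[-n,n]^d$. In both models the vertices carry independent fair marks, and a finite $\omega$-cluster takes the color given by the mark of its lexicographically first vertex.

For the lattice gas, the graph has the law $\phi$ of the wired random-cluster model with cluster weight $2$ and edge parameter $1-\eee^{-2\beta}$. The block side $b$ will be large. Occupying the liquid sites gives the vapor phase at $z_c$ (the Edwards--Sokal coupling, see \cite{Gri}). Let $X_x$ be the fraction of occupied sites in $Q_x$.

For the Widom--Rowlinson gas take $b=2$, and divide the blocks into \emph{cells}, cubes of side $1/(4d)$. Two points are joined by an edge if their Euclidean distance is at most $1$. In particular points in touching cells are joined. Freeze one point at the center of each cell outside $\Lambda_n$, and weight a Poisson process of intensity $\zeta$ in $\Lambda_n$ by $2^{\#\{\text{finite components}\}}$. Reading vapor as $A$ and liquid as $B$ gives the Widom--Rowlinson measure at $z=\zeta$ with $A$ boundary condition \cite{CCK}. We show below that these measures converge locally in total variation, so that the limit is a Gibbs measure. Let $X_x$ be the fraction of $Q_x$ at Euclidean distance more than $1$ from all $A$ particles.

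In both cases, for small $t\le0$,
\begin{equation}\label{eq:psi}
\beta p(z)-\beta p(z_c)=b^{-d}\,\psi(b^dt)\;.
\end{equation}
Indeed, let $N_\Lambda$ be the number of particles of fugacity $z$ in $\Lambda$. Boundary conditions change $\log\Xi_\Lambda$ only by a surface term. So the left side equals $\lim|\Lambda|^{-1}\log\EE\,(z/z_c)^{N_\Lambda}$ in any Gibbs measure at $z_c$. For the lattice gas this is \eqref{eq:psi}. For the Widom--Rowlinson gas we use also that, given the $A$ particles, the $B$ particles form a Poisson process of intensity $\zeta$ on the region available to them.

Theorems \ref{th:lattice} and \ref{th:wr} thus follow from Theorem \ref{th:gen} once (H1)--(H3) are verified.

\subsection{Dynamics and screening}

An \emph{element} is a lattice edge in the first model and a cell in the second. Each element is assigned to one block. We run a heat-bath dynamics on the elements of $\Lambda_n$, started in equilibrium at time $-n$, and observe it at time $0$. Outside $\Lambda_n$ all edges are open, or all cells are frozen as above. Negative times are divided into periods $j=0,1,\dots$ of equal length, counted backward. The variable $U_{(x,j)}$ contains the randomness used in block $x$ during period $j$, including the marks.

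An update depends on the rest of the configuration only through the vertices that can be joined to the element, and through which of them are connected once the element is emptied.

\begin{definition}
A path is \emph{long} if its diameter is at least $b$. A configuration is \emph{well connected at $x$} if the following holds, and still holds after any single element is emptied: $Q_x$ meets a long path contained in $Q_x^{[2]}$, and any two long paths in $Q_x^{[3]}$ are connected within $Q_x^{[4]}$.
\end{definition}

In each model we shall define good sites so that they have the following property.
\begin{itemize}
\item[(G)] If $(x,j)$ is good then, for all large $n$ and throughout period $j$, the configuration in $Q_x^{[4]}$ is well connected at $x$. It is given by a function, not depending on $n$, of the $U_y$ within distance $9$ of $(x,j)$.
\end{itemize}

\begin{lemma}\label{lem:screen}
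Suppose that goodness is decided by the variables within distance $9$, that sites are bad with probability at most $\varepsilon_0$, and that {\rm(G)} holds. Then the configuration at time $0$ in each block is eventually constant as $n\to\infty$, and the limit satisfies {\rm(H1)} and {\rm(H2)}.
\end{lemma}

\begin{proof}
We use a standard fact about the adjacency relation on $\Z^d$ \cite{Tim}:
\begin{itemize}
\item[(T)] If $\Gamma$ is connected and $O$ is a component of its complement, then the sites of $O$ adjacent to $\Gamma$ form a connected set.
\end{itemize}

By \eqref{eq:peierls} all bad components are finite. Fix one, and go through its finitely many updates in chronological order. We show that each outcome is determined by the variables within distance $10$ of the component. The state of a bad block at the start of its period comes from the previous period, that is, from the same component or from a good site adjacent to it. So it is known.

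Consider an update in period $j$. Let $\Gamma$ be the component of $\{x:(x,j)\text{ bad}\}$ in which it occurs. By induction and (G), the current configuration is known in the blocks of $\Gamma$, and in $Q_{x'}^{[4]}$ for every $x'\notin\Gamma$ adjacent to $\Gamma$. Empty the element, and take a path joining two vertices relevant to the update. A maximal piece of the path outside the blocks of $\Gamma$ begins and ends in blocks $x',x''$ that are adjacent to $\Gamma$ and lie in one component of its complement.

If the piece is not long, it stays in the known region. If it is long, it begins and ends with long paths in $Q_{x'}^{[2]}$ and $Q_{x''}^{[2]}$. By (T), $x'$ and $x''$ are joined by a chain of good sites adjacent to $\Gamma$. Well-connectedness along this chain joins the two ends within the known region. So all relevant connections can be decided there. This proves the convergence and (H1).

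For (H2), take a finite $\omega$-cluster of diameter at least $3$, and let $M$ be the set of blocks it meets. Each of its vertices starts a long path. So if $x\in M$ is good in period $0$, every good site adjacent to $x$ is also in $M$. Add to $M$ all sites adjacent to its good sites. The resulting set $M'$ is finite and connected, and its good sites have all their neighbors in $M'$. Hence the sites of $M'$ adjacent to the infinite component of $\Z^d\setminus M'$ are bad. By (T), applied to that infinite component, they form a connected set. Its hull contains $M$.
\end{proof}

\subsection{Proof of Theorem \ref{th:lattice}}

Let $\phi^1_n$ and $\phi^0_n$ be the wired and free random-cluster measures in $\Lambda_n$. We use two known results, valid for every $\beta>\beta_c$.
\begin{itemize}
\item[(F1)] For an edge $e$ at the origin, $\phi_n^1(e\text{ open})-\phi_n^0(e\text{ open})\le C\eee^{-cn}$.
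\item[(F2)] With $\phi$-probability at least $1-C\eee^{-cb}$, the block $Q_0$ meets a long path in $Q_0^{[2]}$, and any two long paths in $Q_0^{[3]}$ are connected within $Q_0^{[4]}$.
\end{itemize}
For $d\ge3$, (F1) is the mixing theorem of Duminil-Copin, Goswami and Raoufi \cite{DGR}. Estimate (F2) is Pisztora's coarse-graining theorem \cite{Pis}, which holds for all $\beta>\beta_c$ by Bodineau \cite{Bod}. For $d=2$ both follow from exponential decay in the subcritical dual model with wired boundary condition \cite{DRT}. By finite energy, (F2) shows that well-connectedness fails with probability at most $Cb^d\eee^{-cb}$.

Each edge is updated at rate $1$, with the usual monotone coupling. The \emph{upper process} in a region starts with all edges open and keeps the outside open. The \emph{lower process} does the same with closed edges. Any other process using the same updates in the region lies between them. Let $\pi(n)$ be the probability that the two processes in $\Lambda_n$ differ, after time $n$, on a given edge at the origin. Enlarging the region or the time can only decrease this probability. The next argument is that of \cite{MO}; see also \cite{HS}.

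\begin{lemma}\label{lem:mo}
$\pi(n)$ decays faster than any power of $n$.
\end{lemma}

\begin{proof}
For fixed $r$, the two processes in $\Lambda_r$ converge to $\phi_r^1$ and $\phi_r^0$. So $\pi(n)\to0$ by (F1). We claim that
\begin{equation}\label{eq:mo}
\pi(2n)\le Cr^d\pi(n)^2+C\eee^{-cr}\qquad\text{for }r\le n\;.
\end{equation}
Run the two processes in $\Lambda_{2n}$. At time $n$ they differ in $\Lambda_r$ with probability at most $Cr^d\pi(n)$. Given this, they differ at the origin at time $2n$ with probability at most $\pi(n)$.

Otherwise both agree in $\Lambda_r$ with the state $\sigma$ of a stationary process lying between them. From then on they lie between the free and wired dynamics in $\Lambda_r$ started from $\sigma$. The law of $\sigma$ in $\Lambda_r$ is stochastically between $\phi_r^0$ and $\phi_r^1$. So the free dynamics stays above $\phi_r^0$ and the wired one stays below $\phi_r^1$. By (F1) they differ at the origin with probability at most $C\eee^{-cr}$. This proves \eqref{eq:mo}.

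Take $a$ small, and then $n_0$ large with $\pi(n_0)\le a$. Induction in \eqref{eq:mo}, with $r$ a suitable multiple of $(3/2)^i\log(1/a)$, gives $\pi(2^in_0)\le a^{(3/2)^i}$ for all $i$.
\end{proof}

Let the periods have length $b$. Start the upper and lower processes in $Q_x^{[6]}$ at the beginning of period $j+1$. Declare $(x,j)$ good if, throughout period $j$, they agree in $Q_x^{[4]}$ and are well connected at $x$. Property (G) follows from monotonicity.

A disagreement on an edge persists for a unit of time with probability at least $\eee^{-1}$. A failure of well-connectedness in a stationary process persists for a time $cb^{-d}$ with probability at least $c$. Comparing with the expected total durations of these events, we get
\[
\PP\bigl((x,j)\text{ is bad}\bigr)\le Cb^{d+1}\pi(b)+Cb^{2d+1}\eee^{-cb}\;.
\]
By Lemma \ref{lem:mo} we can fix $b$ so that this is at most $\varepsilon_0$. Lemma \ref{lem:screen} gives (H1) and (H2), and the limit has law $\lim\phi_n^1=\phi$.

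For (H3), let $\Lambda$ be the union of the blocks of $\Delta_L$. Since $\phi$ percolates, with probability at least $c$ there are $cL^d$ sites in the central half of $\Lambda$ connected within $\Lambda$ to its boundary. Close all edges leaving $\Lambda$, and require all $\omega$-clusters in $\Lambda$ that touch its boundary to be liquid. By finite energy this costs a factor no smaller than $\eee^{-CL^{d-1}}$. The sites in question now belong to liquid $\omega$-clusters of diameter larger than $L/10$. This is (H3). \qed

\subsection{Proof of Theorem \ref{th:wr}}

Let the periods have length $1$. In each period every cell is resampled once, at an independent uniform time. Points put in a cell can touch at most $n_d$ components, where $n_d$ depends only on $d$. So the conditional probability that the cell is empty is at most
\[
\epsilon_\zeta=2^{n_d}\exp\bigl(-\zeta(4d)^{-d}\bigr)\;.
\]
We generate the new content as a fixed measurable function of its conditional law and of a uniform variable $u$, in such a way that the cell is left empty only if $u\le\epsilon_\zeta$.

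Declare $(x,j)$ good if $u>\epsilon_\zeta$ for all updates in $Q_x^{[6]}$ during periods $j+2$, $j+1$ and $j$. For large $\zeta$ this fails with probability at most $\varepsilon_0$. At a good site, all cells of $Q_x^{[6]}$ are occupied throughout periods $j+1$ and $j$. An update in $Q_x^{[5]}$ then cannot change the number of components. So its conditional law is Poisson, and its outcome depends only on its own $u$. Every such cell is updated in period $j+1$. Well-connectedness is clear when all cells are occupied. Thus (G) holds, and Lemma \ref{lem:screen} gives (H1) and (H2).

The frozen cells are occupied too, so the proof of (H2) also works in each finite volume. Hence a finite $\omega$-cluster of diameter larger than $s$ passes through a given block with probability at most $C\eee^{-s}$, uniformly in $n$. The colored configurations therefore converge locally in total variation, as was claimed.

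For (H3), let $\Lambda$ again be the union of the blocks of $\Delta_L$. Good sites percolate in period $0$, by \eqref{eq:peierls} and (T). So with probability at least $c$ there are $cL^d$ blocks $x$ in the central half of $\Lambda$ such that all cells of $Q_x^{[1]}$ are occupied and are connected, within $\Lambda$, to a point within distance $1$ of its boundary. Given the configuration in $\Lambda$, the shell of width $1$ around $\Lambda$ is empty with probability at least $\eee^{-CL^{d-1}}$, by the Gibbs property. At most $CL^{d-1}$ of the $\omega$-clusters in $\Lambda$ come within distance $1$ of the boundary, and they are now finite. They are all liquid with probability at least $2^{-CL^{d-1}}$. In that case each of the chosen blocks has $X_x=1$ and $X_x^{(L/10)}=0$. \qed

\section{Proof of the virial expansion results}\label{sec:vir}

\noindent\textbf{Proof of part (i) of Theorem \ref{th:vir}.} The function $q(\mu)=\beta p(z_c\eee^\mu)$ is convex, with $q'=\rho$ and $q'(0-)=\rho_v>0$. The expansion to second order gives $q(\mu)=q(0)+\rho_v\mu+O(\mu^2)$ as $\mu\uparrow0$. By convexity,
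\[
0\le\rho_v-q'(\mu)\le\rho_v-\frac{q(\mu)-q(2\mu)}{|\mu|}=O(|\mu|)\;.
\]
Suppose $q=P(q')$ for small $\mu<0$, with $P$ analytic near $\rho_v$. If $P'(\rho_v)$ vanished we would have $q(0)-q(\mu)=O(\mu^2)$, which is false. So $P$ has a local analytic inverse, and $q$ solves the equation $q'=P^{-1}(q)$. The solution of this equation with value $q(0)$ at $0$ is analytic near $0$. It continues the pressure through $z_c$, contradicting Theorem \ref{th:lattice} or \ref{th:wr}. \qed

\medskip
\noindent\textbf{Proof of part (ii).} By the Lee--Yang theorem, $\beta p$ and $\rho$ are analytic on $[0,z_c)$. Also $\rho'(0)=1$, and the FKG inequality gives $z\rho'(z)\ge\rho(1-\rho)>0$ on $(0,z_c)$. So $\rho$ has an analytic inverse on $[0,\rho_v)$. The pressure is therefore an analytic function of the density on that interval, and it continues the sum of the virial series. By part (i) it is singular at $\rho_v$. If $\mathcal R_{\rm Vir}$ exceeded $\rho_v$, the series itself would provide a continuation through $\rho_v$. \qed

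\end{document}
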